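# Centralizers in the free skew field have genus at most one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an arbitrary field $k$, the centralizer of a non-scalar element of a free skew field is the function field of a curve of genus $0$ or $1$ with a rational point, and every such curve occurs. For an element of the free group algebra, the centralizer in the whole free skew field is $k(t)$ with $t$ in the group algebra. The genus bound comes from comparing Riemann–Roch with an inequality of Hanna Neumann type.

## 1. Introduction

Let $k$ be any field, let $X=\{x_1,\dots,x_n\}$ with $n\ge2$, and let $F$ be the free group on $X$. The free algebra, the free group algebra and the free skew field $D$ form a chain
$$k\langle X\rangle\subset kF\subset D.$$
We write $C_B(f)$ for the centralizer of $f$ in a ring $B$.

### Previous results

Let $f$ be non-scalar.

* Bergman [B1] proved that $C_{k\langle X\rangle}(f)$ is a polynomial ring $k[t]$.
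* Miasnikov [M] proved that $C_{kF}(f)$ is either $k[t,t^{-1}]$ or the coordinate ring of the complement of a $k$-point in a proper nonsingular curve. Miasnikov and Myasnikov [MM] recently proved that this curve is a line.
* Cohn [C1] proved that $C_D(f)$ is commutative and conjectured that it is always $k(t)$; see also [S, p. 183]. Derksen and Volčič [DV] disproved the conjecture by finding a non-rational centralizer.

Thus curves other than the line appear on passing from $kF$ to $D$. To my knowledge, no bound on their genus was known. We determine exactly which curves occur.

### Results

**Theorem A.** *For every $f\in D\setminus k$, the centralizer $C_D(f)$ is a function field of one variable over $k$ with a place of degree one, and its genus is at most one.*

**Theorem B.** *Let $a_1,a_2,a_3,a_4,a_6\in k$. Put $x=x_1$, $y=x_2$, $c=xy-yx$ and*
$$w=c^{-1}(x^3+a_2x^2+a_4x+a_6-y^2-a_1xy-a_3y),$$
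$$s=w^2+a_1w-a_2-x-c^{-1}xc,\qquad t=y-xw+ws .$$
*Then $s\notin k$, $st=ts$, $C_D(s)=k(s,t)$, and*
$$t^2+a_1st+a_3t=s^3+a_2s^2+a_4s+a_6 .$$

**Corollary.** *Up to $k$-isomorphism, the centralizers of non-scalar elements of $D$ are exactly the function fields of genus at most one with a place of degree one. If $k$ is perfect, the commutative extensions of $k$ that embed in $D$ over $k$ are exactly $k$, $k(t)$, and the function fields of elliptic curves over $k$.*

*Proof.* By Riemann–Roch, a function field as in Theorem A is the function field of a Weierstrass cubic (a cuspidal one in genus $0$). This gives the first statement. A commutative subfield lies in the centralizer of each of its elements. Over a perfect field, passing to a subfield other than $k$ does not raise the genus, and it preserves the existence of a place of degree one. ∎

The next theorem shows that genus one does not occur for elements of $kF$, nor for elements of some much larger rings.

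**Theorem C.** *Let $B$ be a universal localization of $k\langle X\rangle$ such that $B\otimes_kE$ is a free ideal ring (fir) for every field extension $E/k$. Examples are $k\langle X\rangle$, $kF$, and the coproduct $k(x_1)*_k\dots*_kk(x_n)$. Then $B$ embeds in $D$, and for $f\in B\setminus k$:*

1. *$C_D(f)$ is a rational function field, and $C_B(f)$ consists of all its elements whose poles lie in a certain nonempty set of places.*
2. *If $B=kF$, there is $t\in kF$ with $C_D(f)=k(t)$ and $C_{kF}(f)=k[t]$ or $k[t,t^{-1}]$.*

The main tool for Theorem A is the following inequality.

**Theorem D.** *Let $K=C_D(f)$ with $f\notin k$. Let $U\subset D$ be a right $K$-subspace and $V\subset D$ a left $K$-subspace, both nonzero and finite-dimensional. Then the multiplication map satisfies*
$$\dim_k\ker(U\otimes_KV\to D)\le(\dim_KU-1)(\dim_KV-1).$$

**What is new.** The principal new results are the genus bound in Theorem A, the resulting classification, and Theorem D. Theorem C strengthens the descriptions of centralizers in [M] and [MM]: it treats more rings and computes the centralizer in all of $D$. Its proof uses the principal ideal and Gauss lemma ideas of [MM].

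Priority for non-rational centralizers belongs to [DV], whose example must have genus one by Theorem A. I have not compared the formulas in Theorem B with theirs, and the constructions may overlap. Theorem B is proved in full because the classification needs the exact centralizer, for every cubic over every field. Setting $c=1$ and $a_1=\dots=a_4=0$ gives, up to signs, Dixmier's commuting elements of the Weyl algebra [Di].

## 2. Background

Unadorned tensor products of vector spaces are over $k$. For a ring $R$, the elements of $R^r$ are columns and those of $R^{1\times r}$ are rows. We put $x_0=1$. The following standard facts hold over any ground field.

**(F1)** [C3, Chs. 2 and 7]. The rings $k\langle X\rangle$ and $kF$ are firs. Over a fir, submodules of free modules are free. The skew field $D$ is the universal field of fractions of both rings. Hence the rank over $D$ of a matrix over either ring is its *inner rank*: the least $m$ such that it is a product of a matrix with $m$ columns and a matrix with $m$ rows over that ring. A square matrix is *full* if its inner rank equals its size.

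The skew field $D$ is the universal localization of $k\langle X\rangle$ at the full matrices. Each element of $D$ has the form $\alpha T^{-1}\beta$, with a row $\alpha$, a full matrix $T$ and a column $\beta$ over $k\langle X\rangle$.

**(F2)** [C3, §§3.2, 5.8]. An *atom* is a non-invertible full matrix that is not a product of two non-invertible square matrices. Over $k\langle X\rangle$, every non-invertible full matrix is a product of atoms. *Stable association* is the equivalence generated by $L\mapsto L\oplus1$ and multiplication by invertible matrices. It preserves cokernels and atoms. Every square matrix is stably associated to a *linear* matrix $\sum_{i=0}^nL_ix_i$, where the $L_i$ are scalar matrices.

**(F3)** [C2, Cor. 6.3.6]. If a linear $r\times r$ matrix $\sum L_ix_i$ is not full, there are subspaces $U,V\subset k^r$ with $\dim U>\dim V$ and $L_iU\subset V$ for all $i$.

**(F4)** [S, Thms. 4.7, 4.8]. If $R\to A$ is a universal localization and $M$ is a right $A$-module, then $M\otimes_RA=M$ and $\operatorname{Tor}_1^R(M,A)=0$. The same holds on the left.

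**(F5)** [Le]. Fix a bi-invariant order on $F$. Let $k((F))$ be the Malcev–Neumann skew field of series with well-ordered support. Its skew subfield generated by $kF$ is $D$. For a nonzero series $a$, we write $v(a)\in F$ for the least element of its support, and we put $v(0)=\infty$.

Let $D_E$ be the free skew field on $X$ over an extension $E$ of $k$. Comparing coefficients of series shows that $D\otimes E$ embeds in $D_E$. If $E/k$ is finitely generated, then $D\otimes E$ is a noetherian domain, so $D_E$ is its Ore field of fractions. If $E/k$ is finite, then $D\otimes E=D_E$.

We also use Riemann–Roch and Serre duality on a regular projective curve over $k$. If the curve has a $k$-point and genus $\gamma$, its dualizing sheaf is invertible of degree $2\gamma-2$ [Liu, §§6.4, 7.3].

From now on $f\in D\setminus k$ and $K=C_D(f)$.

## 3. The centralizer is a function field

No novelty is claimed for the statements in this section; compare [C1] and [S]. The first is Bergman's conjugacy theorem [B2].

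**Lemma 3.1.** *After conjugation by a series with leading term $1$, the centralizer of $f$ in $k((F))$ becomes the Laurent series field $k((z))$, where $z>1$ generates a maximal cyclic subgroup $Z$ of $F$.*

*Proof.* Subtract a scalar and rescale, so that $f$ has leading term $g\in F\setminus\{1\}$. Let $Z=C_F(g)$, a maximal cyclic subgroup. Write each series as $u=u'+u''$, with $u''$ supported on $Z$ and $u'$ supported off $Z$. On $\mathfrak m=\{u:v(u)>1\}$ define
$$\Phi(u)=f(1+u')-(1+u')g(1+u'').$$
The map $\varphi(h)=\min(gh,hg)$ is an increasing bijection of $F$, with inverse $h\mapsto\max(g^{-1}h,hg^{-1})$. For $u,\epsilon\in\mathfrak m$ with $v(\epsilon)=h$,
$$\Phi(u+\epsilon)-\Phi(u)=g\epsilon'-\epsilon'g-g\epsilon''+(\text{terms}>\varphi(h)).$$
This difference has leading element $\varphi(h)$. Its leading coefficient is that of $\epsilon$, up to a sign depending only on $h$.

Suppose $\Phi$ has no zero. Put $h(u)=\varphi^{-1}(v(\Phi(u)))>1$ and consider the balls $\mathbb B(u)=\{u+\epsilon:v(\epsilon)\ge h(u)\}$. If $\tilde u\in \mathbb B(u)$, then $\mathbb B(\tilde u)\subset \mathbb B(u)$. The inclusion is strict for $\tilde u=u+\lambda h(u)$ with suitable $\lambda\in k$. Any chain of balls has a common point, namely the union of their compatible initial segments. Zorn's lemma therefore gives a minimal $\mathbb B(u)$, a contradiction.

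So after conjugation $f\in k((z))$, still with leading term $g$. If $b$ commutes with $f$, so does $b'$. If $b'\ne0$, then $v(b')$ commutes with $g$, which is impossible. ∎

Thus $K$ is commutative and $f$ is transcendental over $k$. The $z$-adic valuation restricts to a nontrivial discrete valuation of $K$ with residue field $k$.

**Lemma 3.2.** $[K:k(f)]<\infty$.

*Proof.* Make $D\otimes D$ a bimodule by $a(u\otimes u')b=au\otimes u'b$. It is a free module over $K\otimes K$, and also over the domain $k(f)\otimes k(f)$. In particular $[f,\cdot\,]$ is injective on it.

Derivations extend to universal localizations, so there are $k$-derivations $\partial_i:D\to D\otimes D$ with $\partial_ix_j=\delta_{ij}(1\otimes1)$. Let $\psi_i$ be the bimodule endomorphism sending $1\otimes1$ to $[x_i,1\otimes1]$. Then
$$[b,1\otimes1]=\sum_i\psi_i(\partial_ib)\qquad(b\in D),$$
because both sides are derivations that agree on $X$. If $\partial_if=[f,\theta_i]$ for every $i$, injectivity gives $1\otimes1=\sum\psi_i(\theta_i)$. Applying the multiplication map gives $1=0$. Hence some $\partial_if$ is not in $[f,D\otimes D]$.

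Some coordinate of this $\partial_if$, in a basis over $K\otimes K$, therefore has nonzero image $\xi$ in
$$(K\otimes K)/(f\otimes1-1\otimes f)=K\otimes_{k(f)}K.$$
For $b\in K$, differentiating $bf=fb$ gives $[b,\partial_if]=[f,\partial_ib]$. So $(b\otimes1)\xi=(1\otimes b)\xi$. Write $\xi=\sum\alpha_j\otimes\beta_j$ with the $\beta_j$ independent over $k(f)$. The $k(f)$-span of the finitely many $\alpha_j$ is then a nonzero ideal of $K$, so it equals $K$. ∎

This proves Theorem A except for the genus bound.

## 4. Proof of Theorem D

We begin with a statement about the free group. Counting leading terms is in the spirit of the proofs of the Hanna Neumann inequality by orderings [Mi]. The left order used below expresses the known relative convexity of maximal cyclic subgroups [ADS].

**Lemma 4.1.** *Let $Z=\langle z\rangle$ be a maximal cyclic subgroup of $F$, and let $\mathcal A,\mathcal B\subset F/Z$ be finite and nonempty. Then*
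$$\sum_{g\in F}\max(|\mathcal A\cap g\mathcal B|-1,\,0)\le(|\mathcal A|-1)(|\mathcal B|-1).$$

*Proof.* Let $J$ be the augmentation ideal of $kF$.

*Step 1: if $z-1=be$ with $b\in kF$ and $e\in J$, then $b$ is a unit.* Declare $g\prec g'$ if $gzg^{-1}<g'zg'^{-1}$, or if $g'=gz^m$ with $m>0$. Since $C_F(z)=Z$, this is a left-invariant total order. Nothing lies strictly between $1$ and $z$ in it.

If $gh$ is the $\prec$-greatest element of $\operatorname{Supp}(b)\operatorname{Supp}(e)$, then $h$ is the greatest element of $\operatorname{Supp}(e)$. So this product is represented only once, and it lies in $\operatorname{Supp}(be)$. The same holds for the least element. Hence $\operatorname{Supp}(b)\operatorname{Supp}(e)=\{1,z\}$.

As $0\neq e\in J$, its support has at least two elements. So every $g\in\operatorname{Supp}(b)$ carries the least of them to $1$. Thus $b$ is a monomial.

*Step 2.* Let $I\subset k[F/Z]$ be the submodule of elements with coefficient sum zero, so that $I=J/kF(z-1)$. The left module $J$ is free on the $x_i-1$. Let $\zeta\in kF^{1\times n}$ be the coordinate row of $z-1$.

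Suppose $\eta\in kF^{1\times n}\cap D\zeta$. The matrix with rows $\zeta,\eta$ has inner rank $1$ by (F1), so $\zeta=b\theta$ and $\eta=b'\theta$ over $kF$. By Step 1, $b$ is a unit, so $\eta\in kF\zeta$. We obtain an embedding of left $kF$-modules
$$I\hookrightarrow D^{1\times n}/D\zeta\cong D^{1\times(n-1)}\subset k((F))^{1\times(n-1)}.$$

*Step 3.* For $0\ne u\in I$, let $u_i$ be its first nonzero coordinate, and put $\nu(u)=(i,v(u_i))$. The map $\nu$ is $F$-equivariant, and $F$ acts freely on its target $\{1,\dots,n-1\}\times F$. By Gaussian elimination, the set $\nu(H)$ of values on a finite-dimensional $k$-subspace $H$ has exactly $\dim H$ elements. For two such subspaces it follows that
$$\sum_g\dim(H\cap gH')\le\sum_g|\nu(H)\cap g\nu(H')|\le\dim H\cdot\dim H'.$$
Take $H=I\cap k\mathcal A$ and $H'=I\cap k\mathcal B$. ∎

*Proof of Theorem D.* Let $\Lambda$ be the centralizer of $f$ in $k((F))$. Elements of $\Lambda$ that are independent over $K$ are both left and right independent over $D$. To see this, normalize a shortest relation to have one coefficient $1$, and take its commutator with $f$. The result is shorter, so all coefficients of the original relation lie in $K$.

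It follows that a $K$-basis of $U$ is a right $\Lambda$-basis of $U\Lambda$, and similarly for $\Lambda V$. So $U\otimes_KV$ embeds in $U\Lambda\otimes_\Lambda\Lambda V$. By Lemma 3.1, it now suffices to prove the inequality for right and left $\Lambda$-subspaces $U,V$ of $k((F))$, where $\Lambda=k((z))$ and the tensor product is over $\Lambda$.

Choose $0\ne u_1\in U$ and put $g_1=v(u_1)$. Restriction of series to the coset $g_1Z$ is right $\Lambda$-linear, and its kernel in $U$ is a complement of $u_1\Lambda$. Continuing in this kernel gives a basis $u_i$ of $U$ whose leading terms $g_i$ lie in distinct cosets $g_iZ$. Likewise $V$ has a basis $v_j$ whose leading terms $h_j$ lie in distinct cosets $Zh_j$. We scale all leading coefficients to $1$.

Put $\mathcal A=\{g_iZ\}$ and $\mathcal B=\{h_j^{-1}Z\}$. Then
$$I_g=\{(i,j,m):g_iz^mh_j=g\}$$
has $|\mathcal A\cap g\mathcal B|$ elements.

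Give a nonzero tensor $\xi=\sum u_i\otimes\lambda_{ij}v_j$ the weight $\min_{i,j}g_i\,v(\lambda_{ij})\,h_j$. If $\xi$ has weight at least $g$, let $\operatorname{in}_g\xi\in k^{I_g}$ be the vector whose $(i,j,m)$ entry is the coefficient of $z^m$ in $\lambda_{ij}$. This vector vanishes exactly when the weight exceeds $g$. The sum of its entries is the coefficient of $g$ in $\sum u_i\lambda_{ij}v_j$.

Let $H$ be a finite-dimensional $k$-subspace of the kernel of multiplication, filtered by weight. Then $H_{\ge g}/H_{>g}$ embeds in the sum-zero subspace of $k^{I_g}$. Hence $\dim H\le\sum_g\max(|I_g|-1,0)$, and Lemma 4.1 applies. ∎

## 5. The genus bound

Let $E$ be a second copy of $K$, to be used as a field of central scalars. Write $e\mapsto\hat e$ for the isomorphism $E\to K$. Let $W$ be the regular projective curve with function field $E$, and let $\gamma$ be its genus.

Put $A=D\otimes E$, an Ore domain with field of fractions $D_E$. Let $M$ be $D$, regarded as a right $A$-module by
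$$m\cdot(d\otimes e)=\hat e\,m\,d.$$
We will resolve $M$ by vector bundles on $W$. If $\gamma\ge2$, the resolution yields more relations than Theorem D allows.

### 5.1. A minimal presentation

**Lemma 5.1.** *Let $R\subset A$ be a fir of which $A$ is a universal localization. Let $\ell$ be a row of $r$ elements of a right $A$-module $N$. Suppose $\ell L=0$ for some $L\in M_r(R)$ that is invertible over $D_E$. Then $L=L'L''$ in $M_r(R)$, where*
$$\{b\in R^r:\ell b=0\}=L'R^r,\qquad\{b\in A^r:\ell b=0\}=L'A^r.$$
*If $\ell\ne0$ and $L$ is an atom, we may take $L'=L$. The mirror statements hold for left modules.*

*Proof.* Let $N_0=\ell R^r\subset N$, and let $P$ be the kernel of $R^r\to N_0$. It is a free module. Since $\operatorname{Tor}_2^R=0$, (F4) gives $\operatorname{Tor}_1^R(N_0,A)=0$ and an exact sequence
$$0\to\operatorname{Tor}_1^R(N/N_0,A)\to N_0\otimes_RA\to N.$$
Thus $P\otimes_RA$ embeds in $A^r$, and $P$ has rank at most $r$. A basis of $P$ forms the columns of a matrix $L'$, and $L=L'L''$. As $L$ is invertible over $D_E$, the matrix $L'$ is square and invertible over $D_E$.

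Consequently $N_0\otimes_RA=A^r/L'A^r$ is a torsion $A$-module. On the other hand, $N/N_0$ has a free resolution of length one, so the displayed Tor group embeds in a free $A$-module. It is therefore zero, which gives the second equality.

If $\ell\neq0$, then $L'$ is not invertible. If moreover $L$ is an atom, $L''$ must be invertible. ∎

By (F1), the lemma applies to $R=E\langle X\rangle$.

**Lemma 5.2.** *There are a full linear $r\times r$ matrix $L=\sum_{i=0}^nL_ix_i$, with $L_i\in M_r(E)$, and a row $\ell\in M^{1\times r}$ such that:*

1. *the sequence $0\to A^r\xrightarrow{L}A^r\xrightarrow{\ell}M\to0$ is exact;*
2. *$E^r\cap LA^r=0$ and $E^{1\times r}\cap A^{1\times r}L=0$.*

*Proof.* Let $R=E\langle X\rangle$. Write $f=\alpha T^{-1}\beta$ as in (F1), and let $\sigma\in E$ satisfy $\hat\sigma=f$. The matrix
$$\begin{pmatrix}T&\beta\\ \alpha&\sigma\end{pmatrix}$$
over $R$ is full, since its Schur complement $1\otimes\sigma-f\otimes1$ is nonzero. It annihilates the nonzero row $(-\alpha T^{-1},1)$ over $M$. So one of its atomic factors annihilates a nonzero row over $M$.

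This property says that the cokernel has a nonzero homomorphism to $M$, so it is preserved by stable association. By (F2), some linear atom has the property. Choose such an $L$ of least size $r$, and choose $\ell\ne0$ with $\ell L=0$. Since $M$ is one-dimensional over $D$, Lemma 5.1 gives (1).

Suppose $0\ne c\in E^r\cap LA^r$. Then $\ell c=0$, so $c=Lb$ with $b\in R^r$ by Lemma 5.1. Let $\mu$ be a longest word occurring in $b$, with coefficient $b_\mu\in E^r$. Comparing coefficients of $x_i\mu$ gives $L_ib_\mu=0$ for all $i\ge1$. Thus $Lb_\mu$ is a constant column, and it is nonzero because $L$ is full.

After multiplication on both sides by matrices in $GL_r(E)$, we therefore have
$$L=\begin{pmatrix}L^*&0\\ *&1\end{pmatrix}.$$
Then $L^*$ is a smaller linear matrix stably associated to $L$, contradicting minimality.

For rows, consider the left module $A^{1\times r}/A^{1\times r}L$. It is nonzero, since a left inverse of $L$ over $A$ would be its two-sided inverse, contrary to (1). The mirror form of Lemma 5.1, applied to its standard generators, gives
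$$R^{1\times r}\cap A^{1\times r}L=R^{1\times r}L.$$
The mirror of the preceding argument now finishes the proof. ∎

### 5.2. Extending the presentation over $W$

A *lattice* is a coherent subsheaf of rank $r$ of the constant sheaf $E^r$ on $W$. It is a vector bundle. For a lattice $\mathcal E$, the quasi-coherent sheaf $\mathcal E_D=\mathcal E\otimes_kD$ is a subsheaf of $A^r$. It carries a right $D$-action, and $H^i(\mathcal E_D)=H^i(\mathcal E)\otimes D$. We write $\mathcal E|_p$ for the fibre at a closed point $p$.

**Lemma 5.3.** *Let $L\in M_r(A)$, and suppose that $0\to A^r\xrightarrow{L}A^r\xrightarrow{\ell}M\to0$ is exact. Let $\mathcal E,\mathcal F$ be lattices with $L\mathcal E_D\subset\mathcal F_D$. Then $\deg\mathcal F\ge\deg\mathcal E$.*

*If, in addition, $L:\mathcal E|_p\otimes D\to\mathcal F|_p\otimes D$ is bijective at every closed point $p$, then $\deg\mathcal F-\deg\mathcal E=1$ and*
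$$0\to\mathcal E_D\xrightarrow{L}\mathcal F_D\xrightarrow{\ell}M\to0\tag{1}$$
*is exact, where $M$ denotes the constant sheaf.*

*Proof.* Twist by a line bundle of large degree and take global sections. This gives an injection of finite-dimensional right $D$-spaces. By Riemann–Roch its cokernel has dimension $\deg\mathcal F-\deg\mathcal E$, which is therefore non-negative.

Under the additional hypothesis, the snake lemma shows that a uniformizer at $p$ acts bijectively on the stalk at $p$ of $\mathcal F_D/L\mathcal E_D$. So every stalk equals the generic stalk $M$, which proves (1). Taking sections of a high twist of (1) gives $\deg\mathcal F-\deg\mathcal E=\dim_DM=1$. ∎

Now fix $L$ and $\ell$ as in Lemma 5.2. The next step is a form of Langton's semistable reduction [La].

**Lemma 5.4.** *There are lattices $\mathcal E,\mathcal F$ such that $L_i\mathcal E\subset\mathcal F$ for all $i$, the sequence (1) is exact, and $\deg\mathcal F-\deg\mathcal E=1$.*

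*Proof.* Pairs with $L_i\mathcal E\subset\mathcal F$ for all $i$ exist. By Lemma 5.3 we may choose one that minimizes $\deg\mathcal F-\deg\mathcal E$.

The fibre map at $p$ is given by a linear matrix over $k(p)\langle X\rangle$, acting on columns over $D\otimes k(p)=D_{k(p)}$. If it is not bijective, that matrix is not full. Then (F3) gives $k(p)$-subspaces $U\subset\mathcal E|_p$ and $V\subset\mathcal F|_p$ with $\dim U>\dim V$ and $L_iU\subset V$ for all $i$.

Replace $\mathcal E$ and $\mathcal F$ by the preimages of $U$ and $V$. This lowers $\deg\mathcal F-\deg\mathcal E$ by $[k(p):k](\dim U-\dim V)$, a contradiction. So all fibre maps are bijective, and Lemma 5.3 applies. ∎

### 5.3. Proof of Theorem A

Regard the dualizing sheaf $\omega$ as a subsheaf of $E$. Put $\mathcal G=\mathcal Hom(\mathcal E,\omega)$, whose generic fibre is $E^{1\times r}$. Tensor (1) with $\mathcal G$ over $\mathcal O_W$, and identify $E^{1\times r}\otimes_EM$ with $M^r$ by $c\otimes m\mapsto(\hat c_im)_i$. We obtain an exact sequence
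$$H^0(\mathcal G\otimes\mathcal F)\otimes D\to M^r\xrightarrow{\ \delta\ }H^1(\mathcal G\otimes\mathcal E)\otimes D .$$
Compose $\delta$ with the maps induced by evaluation $\mathcal G\otimes\mathcal E\to\omega$ and the trace $H^1(\omega)\to k$. The result is a right $D$-linear map $\rho:M^r\to D$. It therefore has the form
$$\rho(m_1,\dots,m_r)=\sum_i\rho_im_i,\qquad\rho_i\in D.$$

A section $\kappa\in H^0(\mathcal G\otimes\mathcal F)$ is determined by its generic value, a matrix $(\kappa_{ij})$ over $E$. Its image in $M^r$ is $(\sum_j\hat\kappa_{ij}\ell_j)_i$. By exactness,
$$\sum_{i,j}\rho_i\,\hat\kappa_{ij}\,\ell_j=0\quad\text{in }D.\tag{2}$$

*The $\ell_j$ are left independent over $K$.* A relation $\sum\hat c_j\ell_j=0$ says that $\ell c=0$. Hence $c\in E^r\cap LA^r=0$.

*The $\rho_i$ are right independent over $K$.* Suppose $\sum\rho_i\hat c_i=0$ with $0\ne c\in E^{1\times r}$. Let $\mathcal N$ be the line bundle $\mathcal G\cap Ec$. Then $\rho$ vanishes on $H^0(\mathcal N\otimes M)=\{(\hat c_im)_i:m\in M\}$. Consider the exact sequence
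$$H^0(\mathcal N\otimes M)\to H^1(\mathcal N\otimes\mathcal E)\otimes D\xrightarrow{L}H^1(\mathcal N\otimes\mathcal F)\otimes D .$$
Evaluation $\mathrm{ev}:\mathcal N\otimes\mathcal E\to\omega$ and the trace define a right $D$-linear functional on the middle term. By naturality of the connecting map, it kills the image of the first arrow. So it factors through $L$.

By Serre duality, the right $D$-linear functionals on the last term form the space $\operatorname{Hom}(\mathcal N\otimes\mathcal F,\omega)\otimes D$. Hence there are maps $\psi_\alpha:\mathcal N\otimes\mathcal F\to\omega$ and elements $d_\alpha\in D$ with
$$\mathrm{ev}\otimes1=\sum_{\alpha,i}(\psi_\alpha\circ L_i)\otimes d_\alpha x_i\quad\text{in }\operatorname{Hom}(\mathcal N\otimes\mathcal E,\omega)\otimes D.$$
Pass to the generic point and insert the generator $c$ of $\mathcal N$. The identity becomes $c=bL$ for a row $b\in A^{1\times r}$. This contradicts Lemma 5.2(2).

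So $U=\sum\rho_iK$ and $V=\sum K\ell_j$ both have dimension $r$. By (2), the map $\kappa\mapsto\sum\rho_i\otimes\hat\kappa_{ij}\ell_j$ embeds $H^0(\mathcal G\otimes\mathcal F)$ in the kernel of $U\otimes_KV\to D$.

The bundle $\mathcal G\otimes\mathcal F$ has rank $r^2$ and degree
$$r(\deg\mathcal F-\deg\mathcal E)+r^2(2\gamma-2)=r+r^2(2\gamma-2).$$
Riemann–Roch and Theorem D now give
$$r+r^2(\gamma-1)\le\dim_kH^0(\mathcal G\otimes\mathcal F)\le(r-1)^2 .$$
Hence $\gamma\le1$. ∎

## 6. Proof of Theorem B

### 6.1. The identities

Put
$$\phi(T)=T^3+a_2T^2+a_4T+a_6,\qquad P=\phi(x)-y^2-a_1xy-a_3y=cw,$$
$$x'=c^{-1}xc,\qquad y'=c^{-1}yc,\qquad\bar w=w+a_1,\qquad\nu=x+x'+a_2,$$
$$\eta=y'+a_1x'+a_3,\qquad\beta=x'^2+x'x+x^2+a_2(x+x')+a_4 .$$
Then $s=w\bar w-\nu$ and $[x',\eta]=c$. Expanding $c^{-1}[P,x]$ and $c^{-1}[P,y]$ by the Leibniz rule gives
$$wx-x'w=y+\eta,\qquad\bar wy-y'w=\beta.\tag{3}$$

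**Commutation.** The first identity in (3) gives $t=sw-\eta-wx'$. Using also $t=y-xw+ws$, we get $st-ts=\Theta(s)$, where
$$\Theta(b)=b(y-xw)+(\eta+wx')b .$$
We have $\eta+wx'=y'+\bar wx'+a_3$, and (3) gives $wx-x'\bar w-a_3=y+y'$. Hence
$$\begin{aligned}\Theta(w\bar w)&=\bar wwy-\bar w(y+y')w+y'\bar ww\\&=\bar w(\beta-a_1y)-(\beta-a_1y')w=w\beta-\beta w.\end{aligned}$$
Next, $\nu x=\beta-a_4-x'^2-a_2x'$ and $x'\nu=\beta-a_4-x^2-a_2x$. Hence
$$\begin{aligned}\Theta(\nu)-(w\beta-\beta w)&=\nu y+\eta\nu-w(x^2+a_2x)+(x'^2+a_2x')w\\&=\nu y+\eta\nu-(y+\eta)x-(x'+a_2)(y+\eta)\\&=[x,y]-[x',\eta]=0.\end{aligned}$$
So $\Theta(s)=0$, that is, $st=ts$.

**The equation.** Put $\tilde t=t+a_1s+a_3$ and
$$q=q(x,s)=x^2+xs+s^2+a_2(x+s)+a_4.$$
By (3),
$$\begin{aligned}y\bar w+w\tilde t&=(y+a_3-wx)w+\bar wy+w\bar ws\\&=\beta-x'(s+\nu)+(s+\nu)s=q.\end{aligned}\tag{4}$$
Since $xq-qs=\phi(x)-\phi(s)$ and $s$ commutes with $\tilde t$,
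$$\begin{aligned}t\tilde t&=y\tilde t-x(w\tilde t)+(w\tilde t)s\\&=y(y-xw+a_3)+xy\bar w-\phi(x)+\phi(s)\\&=cw-P+\phi(s)=\phi(s).\end{aligned}$$
This is the Weierstrass equation.

**$s$ is not a scalar.** Choose the bi-order on $F$ so that elements of larger total exponent sum are smaller. Let $\deg a$ be the total exponent sum of $v(a)$. Then $\deg w=\deg x=\deg x'=1$, so $\deg s=2$.

As a commutative polynomial, $P$ is irreducible over every extension of $k$, because $h^2+a_1xh+a_3h$ never has degree $3$ for a polynomial $h(x)$. So $k(s,t)$ is the function field of the given cubic.

### 6.2. The centralizer is no larger

Use the notation of Section 5 with $f=s$. Let $\sigma,\tau\in E$ correspond to $s,t$, and put $E_0=k(\sigma,\tau)$. Consider the following matrix over $E_0\langle X\rangle$:
$$\Gamma=\begin{pmatrix}y-\tau&\sigma-x\\ a_1y-q(x,\sigma)&\ y+\tau+a_1\sigma+a_3\end{pmatrix}.$$
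When the variables commute, its determinant is $-P$. So $\Gamma$ is full and not invertible.

*We claim that $\Gamma$ is an atom over $E\langle X\rangle$.* Suppose it is a product of two square matrices. Substitute generic $m\times m$ matrices for the variables. The determinant of $\Gamma$ becomes a nonzero polynomial of degree at most $3m$.

For $m=1$, irreducibility of $P$ shows that the determinant of one factor has degree $3$. Restricting to diagonal matrices shows that the determinant of this factor has degree at least $3m$ for every $m$. So the other factor has constant nonzero determinant for every $m$.

That factor is stably associated to a matrix $I-\sum_{i\ge1}C_ix_i$ whose determinant is $1$ under every matrix substitution. Given indices $i_1,\dots,i_m$, substitute
$$x_i=\lambda\sum_{j:\,i_j=i}e_{j,j+1},$$
where the $e_{j,j+1}$ are matrix units with indices modulo $m$, and $\lambda$ is an indeterminate. This yields $\det(I-\lambda^mC_{i_1}\cdots C_{i_m})=1$. So every product of the $C_i$ is nilpotent.

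By Levitzki's theorem, a semigroup of nilpotent matrices is simultaneously strictly triangularizable. Thus $I-\sum C_ix_i$ is invertible, which proves the claim.

Make $D$ a left $A$-module by $(d\otimes e)\cdot b=db\hat e$. The definition of $t$ and identity (4) say that $\Gamma\binom1w=0$ in this module. By Lemma 5.1,
$$A^{1\times2}/A^{1\times2}\Gamma\cong D.$$
Since $\Gamma$ is defined over $E_0$, the left side has the form $N\otimes_{E_0}E$ for a left $D\otimes E_0$-module $N$. Comparing dimensions over $D$ gives $[E:E_0]\dim_DN=1$. Hence $C_D(s)=k(s,t)$. ∎

## 7. Proof of Theorem C

The first two examples satisfy the hypothesis by (F1). The third is obtained by inverting all nonzero one-variable polynomials. After tensoring with a field $E$, it becomes a coproduct of principal ideal domains over $E$, and a coproduct of firs over a field is a fir [C2, §5.3].

**The embedding.** Being a fir, $B$ embeds in a skew field. So the matrices inverted in $B$ are full, and there is a natural map $B\to D$. By Cramer's rule [C3, §7.1], for each $b\in B$ some $b\oplus I$ is associated over $B$ to a matrix over $k\langle X\rangle$. If $b$ maps to $0$ in $D$, that matrix is not full. It is then singular over every skew field containing $B$, so $b=0$.

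**Rationality.** Use the notation of Section 5, with $R=B\otimes E$. The element $1\in M$ is annihilated by the nonzero element $f\otimes1-1\otimes\sigma$ of $R$, where $\hat\sigma=f$. By Lemma 5.1, there is $0\neq a\in R$ such that the annihilators of $1\in M$ in $R$ and in $A$ are $aR$ and $aA$.

Write $a=\sum b_i\otimes e_i$, with the $b_i$ independent over $k$ and all $e_i\neq0$. Put $\mathcal O=\mathcal O_W$ and $\mathcal E=\bigcap_ie_i^{-1}\mathcal O$. At each closed point $p$, the map $a:\mathcal E_D\to\mathcal O_D$ is given on the fibre by a nonzero element
$$a(p)\in B\otimes k(p)\subset D_{k(p)}.$$
So the fibre maps are bijective, and Lemma 5.3 gives $\deg\mathcal E=-1$.

The $e_i$ are global sections that generate the degree one line bundle $\mathcal E^{-1}$. Two of them must be independent, and their ratio has degree one. Hence $W\cong\mathbb P^1_k$.

**The ring $C_B(f)=K\cap B$.** Let $S$ be the set of poles of elements of $K\cap B$. It is nonempty because $f\notin k$.

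Let $p\in S$, and choose $e\in E$ with a pole at $p$ and $\hat e\in B$. Then $1-\hat e\otimes e^{-1}$ annihilates $1\in M$, so it equals $aa'$ for some $a'\in R$. Its reduction at $p$ is $1$. Scale $a$ and $a'$ by powers of a uniformizer so that both are integral at $p$ with nonzero reduction. Since $B\otimes k(p)$ is a domain, the two powers cancel and the reductions have product $1$. Thus $a(p)$ is a unit of $B\otimes k(p)$.

Let $G$ be an effective divisor supported on $S$. Filtering by fibres shows that
$$a:(\mathcal E(G)/\mathcal E)\otimes B\to(\mathcal O(G)/\mathcal O)\otimes B$$
is bijective. Also $H^1(\mathcal E)=0$, since $\mathcal E\cong\mathcal O_{\mathbb P^1}(-1)$. So for every $e\in H^0(\mathcal O(G))$ there is $h\in B\otimes H^0(\mathcal E(G))$ with
$$1\otimes e-ah\in B\otimes H^0(\mathcal O)=B.$$
Applying this element to $1\in M$ gives $\hat e\in B$. This proves part 1.

**The case $B=kF$.** Reversing the bi-order if necessary, assume $v(f)<1$. The place of degree one given by Lemma 3.1 is then a pole of $f$. Choose a generator $t$ of $K$ whose only pole is this place. By part 1, $t\in kF$. If $S$ contains no other place, then $C_{kF}(f)=k[t]$.

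Otherwise, let $\pi(t)$ be the irreducible polynomial of another place in $S$. By part 1 it is a unit of $kF$. For any root $\alpha\in\bar k$ of $\pi$, the element $t-\alpha$ is therefore a unit of $\bar kF$. Since $F$ is bi-orderable, units are monomials, so $t=\alpha+\mu g$ with $\mu\neq0$ and $1\ne g\in F$.

Thus $\alpha$ is the coefficient of $1$ in $t$. It lies in $k$ and is uniquely determined. So $S$ has exactly two places, $K=k(g)$, and $C_{kF}(f)=k[g,g^{-1}]$. ∎
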